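\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}[1]{\mathbf{1}[#1]}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{A Single Logarithm Suffices for Exact Matrix Completion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider exact matrix completion, where an $n\times n$ matrix of rank $r$ and incoherence $\mu$ has to be reconstructed from randomly revealed entries. We prove that nuclear norm minimization succeeds with probability $1-\delta$ from $O(\mu nr\log(n/\delta))$ entries, whatever the rank and the condition number. This meets the lower bound of Cand\`es and Tao and removes the factor $\log(\mu r)$ from the upper bound of Ding and Chen. The proof also replaces $\log^2 n$ by $\log n$ in three related settings:
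\begin{enumerate}
\item Completion of arbitrary rank-$r$ matrices from entries sampled by leverage scores.
\item Recovery from random coefficients in an arbitrary orthonormal basis.
\item Robust completion and robust PCA, with any constant fraction below $1/2$ of the observations corrupted at random locations.
\end{enumerate}
Our construction of dual certificates has a parallel in the dimension-free analysis of the coordinate-wise median-of-means, due to Bertolotti, Russo, Schwiegelshohn and Shyam.
\end{abstract}

\section{Introduction}

A matrix of low rank has far fewer degrees of freedom than entries, so one may hope to reconstruct it from a small random sample. The first question about any such procedure is how large the sample has to be. Let $M\in\R^{n_1\times n_2}$ have rank $r$, put $n=n_1+n_2$, and let $\Omega$ be the set of revealed positions. The standard estimator is the solution of the convex program
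\begin{equation}\label{eq:nnm}
\min_X\ \|X\|_*\qquad\text{subject to}\qquad X_a=M_a\ \text{ for all } a\in\Omega,
\end{equation}
where $\|X\|_*$ is the sum of the singular values. Let $M=UDV^*$ be a compact singular value decomposition, and let $u_i,v_j\in\R^r$ be the rows of $U$ and $V$. The numbers $\|u_i\|_2^2$ and $\|v_j\|_2^2$ are the \emph{leverage scores}. The matrix is \emph{$\mu$-incoherent} if they are at most $\mu r/n_1$ and $\mu r/n_2$, respectively.

The sample complexity of this problem has been studied since Cand\`es and Recht \cite{CR09} gave the first guarantee for \eqref{eq:nnm}. Cand\`es and Tao \cite{CT10} proved that every method needs $\Omega(\mu nr\log n)$ uniformly random entries, and came within polylogarithmic factors of $nr$ under a stronger form of incoherence. Gross \cite{Gross11} and Recht \cite{Recht11} obtained $O(\mu nr\log^2n)$, assuming in addition that all entries of $UV^*$ are small. Chen \cite{Chen15} removed this assumption. Finally, Ding and Chen \cite{DC20} reached $O(\mu nr\log(\mu r)\log n)$ with a leave-one-out analysis. This is the best general bound that we know of. It is tight when $\mu r$ is constant, but it is again of order $\mu nr\log^2n$ once $\mu r$ is a power of $n$.

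\subsection{Our Contributions}

We close the gap: $O(\mu nr\log(n/\delta))$ uniformly random entries suffice for \eqref{eq:nnm} to return $M$ with probability $1-\delta$ (Corollary~\ref{cor:uniform}). This is optimal jointly in $\mu$, $n$, $r$ and $\delta$, see Section~\ref{sec:lb}.

As usual, we construct a dual certificate. This is a matrix $Y$ supported on $\Omega$ whose projection $\cP Y$ onto the tangent space at $M$ is very close to $Z=UV^*$, and whose remaining part has small operator norm. The golfing scheme of Gross \cite{Gross11} splits the sample into $O(\log n)$ batches and uses each batch to halve a residual. The residual must shrink in every row, column and entry at once, and the union bound over these makes each batch larger by a second factor of $\log n$.

Bertolotti, Russo, Schwiegelshohn and Shyam \cite{BRSS} remove a second logarithm of the same kind from mean estimation. Their batches are only large enough to be accurate in mean square. They combine the batches by a coordinate-wise median, bound the error in each coordinate by squared errors of batches in that coordinate, and interchange the sums. Only Euclidean norms remain, so the dimension never appears. We likewise use small batches in golfing, see Algorithm~\ref{alg:golf}. There $E_a$ is the matrix with a single one in position $a$, both $\lambda$ and $T$ are of order $\log(n/\delta)$, and a batch has only $O(\mu nr)$ entries in expectation. The algorithm is a device of the proof. The estimator is still \eqref{eq:nnm}.

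\begin{algorithm}
\caption{\textsc{ClippedGolfing}$(Z)$}\label{alg:golf}
\begin{algorithmic}
\State $X^{(0)}\gets\lambda Z$
\For{$t=1,\dots,T$}
\State $W^{(t)}\gets\textsc{Clip}(X^{(t-1)})$
\State Draw a batch $\Omega_t$ that contains each $a$ independently with probability $q_a$
\State $\widehat W^{(t)}\gets\sum_{a\in\Omega_t}q_a^{-1}W^{(t)}_aE_a$ and $N^{(t)}\gets\widehat W^{(t)}-W^{(t)}$
\State $X^{(t)}\gets X^{(t-1)}-W^{(t)}-\cP N^{(t)}$
\EndFor
\State Output $\lambda^{-1}\sum_t\widehat W^{(t)}$
\end{algorithmic}
\end{algorithm}

\paragraph{Coordinate-Wise Golfing.}
Ordinary golfing is the case in which \textsc{Clip} is the identity. Batches as small as ours may fail on a constant fraction of the rows, and we let them. The role of the median is played by \textsc{Clip}. Like the gradient of the geometric median objective used in \cite{BRSS}, it normalizes whatever is far from its target, so a row that has fallen behind has bounded influence on the others. We charge the damage to each row, column and entry to its own variance and interchange the sums, which leaves a single Frobenius norm. The clipped steps are not in the tangent space. This does no harm, because the part that was clipped off stays in the residual and the steps telescope.

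\paragraph{Leveraged Sampling, Other Bases and Corruptions.}
We analyze Algorithm~\ref{alg:golf} once, for a general basis, and obtain three further results. Every matrix of rank $r$ is recovered from $O(nr\log(n/\delta))$ entries sampled by leverage scores (Theorem~\ref{thm:mc}), improving the bound $O(nr\log^2n)$ of Chen, Bhojanapalli, Sanghavi and Ward \cite{CBSW15}. A matrix of coherence $\nu$ with respect to any orthonormal basis is recovered from $O(\nu nr\log(n/\delta))$ coefficients (Theorem~\ref{thm:basis}), improving the bound $O(\nu nr\log^2n)$ of Gross \cite{Gross11}. Under the usual joint incoherence condition, the same number suffices when a constant fraction of the observations is corrupted (Theorem~\ref{thm:robust}). This saves a factor $\log n$ over the sample size of Li \cite{Li13} and over the rank condition of Cand\`es, Li, Ma and Wright \cite{CLMW11}. Our absolute constants are large, and we have not optimized them.

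\subsection{Related Work}

Many algorithms other than \eqref{eq:nnm} have been analyzed. Keshavan, Montanari and Oh \cite{KMO10} use $O(nr\max\{r,\log n\})$ entries when the incoherence and the condition number are bounded, which is optimal for $r=O(\log n)$. Kelner, Li, Liu, Sidford and Tian \cite{KLLST23} give fast algorithms with almost optimal sample size for a class that includes random subspaces. Erasures combined with errors are also treated in \cite{CJSC13}.

Golfing was known to need only one logarithm in some special cases. Cand\`es and Plan \cite{CP11} achieve this for sparse vectors by using batches of unequal size and discarding failed ones. For bases of small operator norm, such as the Pauli basis, Gross \cite{Gross11} obtains $O(\nu nr\log n\cdot\log\delta^{-1})$. For those bases our gain is that the two logarithms add. Truncation of the sampling operator within golfing appears in phase retrieval \cite{GKK17}.

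Several of our tools are borrowed. The weighted norms of Section~\ref{sec:mc}, and in substance the variance estimates for them, come from \cite{Chen15,CBSW15}. The inequality for the hyperbolic cosine is due to Pinelis \cite{Pinelis94}, and exponential potentials for processes with negative drift are classical \cite{Hajek82}. Keeping the unused part of an update for later rounds is known in optimization as error feedback \cite{SFDLY14}. Our analysis resembles that of \cite{BRSS} in avoiding a union bound over coordinates, and none of its theorems is needed. For more on coordinate-wise medians, see \cite{ACHLZ26} in mean estimation and \cite{NSW19} in sparse recovery.

\section{Preliminaries}\label{sec:prelim}

Let $\HH$ be either $\R^{n_1\times n_2}$ or, with $n_1=n_2$, the real vector space of Hermitian matrices. The inner product is $\ip XY=\operatorname{tr}(X^*Y)$. We write $\|X\|$ for the operator norm and $\|X\|_F$ for the Frobenius norm. Fix an orthonormal basis $E_1,\dots,E_m$ of $\HH$, where $m=n_1n_2\le n^2/4$. The \emph{coordinates} of $X$ are $X_a=\ip{E_a}X$, and $X_G$ is the vector $(X_a)_{a\in G}$. Program \eqref{eq:nnm} ranges over $\HH$. The set $\Omega$ contains each $a$ independently with probability $p_a$.

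Logarithms are natural. Throughout, $0<\delta\le1/2$ and
\[
\lambda:=\lceil\log(n/\delta)\rceil\ge2,\qquad \delta_0:=n^2e^{-3\lambda}\le\delta^2e^{-2}\le\delta/14 .
\]

Fix $M=UDV^*\in\HH$ of rank $r\ge1$. Define orthogonal projections on $\HH$ by $\cP^\perp X=(I-UU^*)X(I-VV^*)$ and $\cP X=X-\cP^\perp X$. If $Q$ is the partial isometry in the polar decomposition of $\cP^\perp H$, then $\|UV^*+Q\|\le1$. Pairing this matrix with $M+H$ gives the familiar inequality
\begin{equation}\label{eq:subgrad}
\|M+H\|_*\ge\|M\|_*+\ip{UV^*}H+\|\cP^\perp H\|_*\qquad\text{for all }H\in\HH.
\end{equation}

The only outside result we need is the matrix Freedman inequality.

\begin{lemma}[Corollary 1.3 of \cite{Tropp11}]\label{lem:freedman}
Let $A_1,A_2,\dots$ be a finite martingale difference sequence of $d_1\times d_2$ matrices. Suppose that, almost surely, $\|A_k\|\le L$ for all $k$, and both $\sum_k\E_{k-1}A_kA_k^*$ and $\sum_k\E_{k-1}A_k^*A_k$ have norm at most $v$. Then
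\[
\mathbb P\Big[\big\|\textstyle\sum_kA_k\big\|\ge x\Big]\le(d_1+d_2)\exp\Big(-\dfrac{x^2/2}{v+Lx/3}\Big).
\]
In particular, $\|\sum_kA_k\|\le\sqrt{6v\lambda}+3L\lambda$ except with probability $(d_1+d_2)e^{-3\lambda}$.
\end{lemma}

A standard consequence is that the sample determines every matrix in the range of $\cP$.

\begin{lemma}\label{lem:inj}
Suppose that $p_a\ge1/n$ and $p_a\ge\min\{1,100\lambda\|\cP E_a\|_F^2\}$ for all $a$. With probability at least $1-\delta_0$, every $H\in\HH$ satisfies
$\|H\|_F\le2n\,(\|H_\Omega\|_2+\|\cP^\perp H\|_F)$.
\end{lemma}

\begin{proof}
Let $\mathcal RX=\sum_{a\in\Omega}p_a^{-1}X_aE_a$. Then
\[
\cP\mathcal R\cP-\cP=\sum_a\big(\one{a\in\Omega}/p_a-1\big)\,\cP E_a\otimes\cP E_a .
\]
Terms with $p_a=1$ vanish. Since $\sum_a\cP E_a\otimes\cP E_a=\cP$, Lemma~\ref{lem:freedman} applies with $L=v=1/(100\lambda)$. It gives $\|\cP\mathcal R\cP-\cP\|\le1/2$ except with probability $2me^{-3\lambda}\le\delta_0$. In that case
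\[
\tfrac12\|\cP H\|_F^2\le\ip{\cP H}{\mathcal R\cP H}\le n\|(\cP H)_\Omega\|_2^2\le n\big(\|H_\Omega\|_2+\|\cP^\perp H\|_F\big)^2 .
\]
The claim follows from $\sqrt{2n}+1\le2n$.
\end{proof}

We measure errors with the function $\phi(s)=\cosh s-1$. The next lemma takes the place of a tail bound. Its additive term is a variance, so it can be summed over any number of coordinates.

\begin{lemma}[see \cite{Pinelis94}]\label{lem:cosh}
Let $x$ be a fixed vector, and let $\xi_1,\dots,\xi_m$ be independent centered random vectors with $\|\xi_a\|_2\le1$. With $v=\sum_a\E\|\xi_a\|_2^2$, we have
\[
\E\,\phi\Big(\big\|x+\textstyle\sum_a\xi_a\big\|_2\Big)\le e^v\big(\phi(\|x\|_2)+v\big).
\]
\end{lemma}

\begin{proof}
The function $f(z)=\cosh\|z\|_2$ is smooth. The eigenvalues of its Hessian are $\cosh\|z\|_2$ and $\sinh\|z\|_2/\|z\|_2$, and both are at most $f(z)$. Also $f(z+u\xi)\le e^uf(z)$ for $u\ge0$ and $\|\xi\|_2\le1$. As $\int_0^1(1-u)e^u\,du<1$, Taylor's formula gives
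\[
f(z+\xi)\le f(z)+\ip{\nabla f(z)}\xi+\|\xi\|_2^2f(z).
\]
Adding the $\xi_a$ one at a time yields $\E f(x+\sum_a\xi_a)\le e^vf(x)$. Subtract $1$ and use $e^v-1\le ve^v$.
\end{proof}

\section{Coordinate-Wise Golfing}\label{sec:golf}

In this section we analyze Algorithm~\ref{alg:golf} for an arbitrary basis. A \emph{profile} consists of a family $\cG$ of sets of coordinates, called \emph{groups}, a weight $w_G>0$ for each group, and a rate $\rho_a\ge1/n$ for each coordinate. Every coordinate must lie in at least one and at most three groups. For matrix completion, the groups will be the entries, the rows and the columns. Define
\[
s_G(X):=\frac{\|X_G\|_2}{\sqrt{w_G}},\qquad\|X\|_\cG:=\max_{G\in\cG}s_G(X).
\]
The profile is \emph{admissible} if the following conditions hold for all $W\in\HH$ with $\|W\|_\cG\le1$.
\begin{itemize}
\item[(P1)] $\|\cP E_a\|_F^2\le\rho_a$ for all $a$.
\item[(P2)] For each group $G$, the numbers $z_a:=W_a^2\,\|(\cP E_a)_G\|_2^2/w_G$ satisfy $z_a\le\rho_a^2$ and $\sum_az_a/\rho_a\le1$.
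\item[(P3)] $|W_a|\,\|E_a\|\le\rho_a$ for all $a$, and both $\sum_a\rho_a^{-1}W_a^2E_aE_a^*$ and $\sum_a\rho_a^{-1}W_a^2E_a^*E_a$ have norm at most $1$.
\end{itemize}

We run Algorithm~\ref{alg:golf} with $T=200\lambda$, with $q_a=\min\{1,\kappa\rho_a\}$ for $\kappa=20000$, and with
\[
\textsc{Clip}(X)_a:=\frac{X_a}{\bar s_a(X)},\qquad\text{where}\quad\bar s_a(X):=\max\Big\{1,\ \max_{G\ni a}s_G(X)\Big\}.
\]
Since $\bar s_a(X)\ge\max\{1,s_G(X)\}$ for $a\in G$, the matrix $W=\textsc{Clip}(X)$ satisfies $\|W\|_\cG\le1$ and $\|W\|_F\le\|X\|_F$. The sampling error of a round is $N=\sum_a\zeta_aW_aE_a$, where the variables $\zeta_a=\one{a\in\Omega_t}/q_a-1$ are independent and centered. They vanish when $q_a=1$, so in all cases
\begin{equation}\label{eq:zeta}
|\zeta_a|\le\frac1{\kappa\rho_a},\qquad\E\zeta_a^2\le\frac1{\kappa\rho_a}.
\end{equation}
Put $C_0=200\kappa$. Our aim is the following statement.

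\begin{theorem}\label{thm:golf}
Fix an admissible profile, and let $p_a\ge\min\{1,C_0\rho_a\lambda\}$ for all $a$. Fix $Z\in\HH$ with $\|Z\|_\cG\le1$ and $\|Z\|_F\le n$. With probability at least $1-4\delta_0$ there are $Y,S,R\in\HH$ such that $Y$ is supported on $\Omega$,
\begin{equation}\label{eq:cert}
Y=Z+\cP^\perp S-R,\qquad\|S\|\le\frac14,\qquad\|R\|_F\le\frac1{8n^2},
\end{equation}
and $|Y_a|\le400\sqrt{w_G}/p_a$ whenever $a\in G\in\cG$.
\end{theorem}

The proof follows the potential
\[
\Phi(X):=\sum_{G\in\cG}w_G\,\phi(s_G(X))
\]
and has two steps. We first show that subtracting the clipped matrix lowers $\Phi$ by a constant factor. We then show that the sampling error takes back only a small part of this gain.

Let $g(s)=\sinh(s)/s$ and $h(s)=\phi(s)/s^2$, extended continuously to $s=0$. Their power series show that both increase on $[0,\infty)$ and that $g\ge h\ge1/2$. Using also $\sinh s\ge\phi(s)$ and $g(s)=\int_0^1\cosh(su)\,du$, we get
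\begin{equation}\label{eq:gh}
g(s)\ge\max\{1,s\}\,h(s),\qquad g(s')\ge g(s)/e\quad\text{if } s'\ge0\text{ and }|s-s'|\le1 .
\end{equation}
Interchanging the sums over groups and coordinates gives
\begin{equation}\label{eq:phi}
\Phi(X)=\sum_aX_a^2\sum_{G\ni a}h(s_G(X))\ \ge\ \tfrac12\|X\|_F^2 .
\end{equation}

\paragraph{Step 1: A clipped step lowers the potential.}

\begin{lemma}\label{lem:drift}
For every $X\in\HH$, we have $\Phi(X-\textup{\textsc{Clip}}(X))\le\frac{16}{17}\,\Phi(X)$.
\end{lemma}

\begin{proof}
Let $X'=X-\textsc{Clip}(X)$. Abbreviate $s_G=s_G(X)$, $s_G'=s_G(X')$ and $\bar s_a=\bar s_a(X)$. We have $X'_a=(1-1/\bar s_a)X_a$ and $\|X-X'\|_\cG\le1$, so $s_G-1\le s'_G\le s_G$. By \eqref{eq:gh} and the inequality $1-(1-1/\bar s_a)^2\ge1/\bar s_a$,
\[
w_G\big(\phi(s_G)-\phi(s'_G)\big)=w_G\int_{s'_G}^{s_G}u\,g(u)\,du
\ge\frac{g(s_G)}{2e}\big(\|X_G\|_2^2-\|X'_G\|_2^2\big)
\ge\frac{g(s_G)}{2e}\sum_{a\in G}\frac{X_a^2}{\bar s_a}.
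\]
Among the groups containing $a$, let $G(a)$ be one with the largest $s_G$. Then $\bar s_a=\max\{1,s_{G(a)}\}$, and \eqref{eq:gh} gives
\[
\frac{g(s_{G(a)})}{\bar s_a}\ge h(s_{G(a)})\ge\frac13\sum_{G\ni a}h(s_G).
\]
Sum the first display over all groups, and keep for each $a$ only the term of $G(a)$. By \eqref{eq:phi}, this shows $\Phi(X)-\Phi(X')\ge\Phi(X)/(6e)$. Finally, $6e<17$.
\end{proof}

\paragraph{Step 2: A small batch preserves the progress.}

\begin{lemma}\label{lem:noise}
For an admissible profile, every round of Algorithm~\ref{alg:golf} satisfies
\[
\E\big[\Phi(X^{(t)})\mid\Omega_1,\dots,\Omega_{t-1}\big]\le e^{-1/20}\,\Phi(X^{(t-1)}).
\]
\end{lemma}

\begin{proof}
Condition on the earlier batches, and write $X=X^{(t-1)}$ and $W=\textsc{Clip}(X)$. For a group $G$, apply Lemma~\ref{lem:cosh} to
\[
x=\frac{(X-W)_G}{\sqrt{w_G}},\qquad\xi_a=-\frac{\zeta_aW_a(\cP E_a)_G}{\sqrt{w_G}} .
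\]
By \eqref{eq:zeta} and (P2), we have $\|\xi_a\|_2\le1/\kappa$ and $v_G:=\sum_a\E\|\xi_a\|_2^2\le1/\kappa$. Hence
\[
\E\,\phi(s_G(X^{(t)}))\le e^{1/\kappa}\big(\phi(s_G(X-W))+v_G\big).
\]
We now add the variances over all groups and interchange the sums, a step with a parallel in \cite{BRSS}:
\[
\sum_Gw_Gv_G\le\sum_a\frac{W_a^2}{\kappa\rho_a}\sum_G\|(\cP E_a)_G\|_2^2
\le\frac3\kappa\sum_aW_a^2\,\frac{\|\cP E_a\|_F^2}{\rho_a}
\le\frac3\kappa\|X\|_F^2\le\frac6\kappa\Phi(X).
\]
Here we used (P1) and \eqref{eq:phi}. Together with Lemma~\ref{lem:drift}, we obtain
\[
\E\,\Phi(X^{(t)})\le e^{1/\kappa}\Big(1-\frac1{17}+\frac6\kappa\Big)\Phi(X)\le e^{7/\kappa-1/17}\,\Phi(X)\le e^{-1/20}\,\Phi(X).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:golf}]
Coordinate $a$ lies in some batch with probability at most $\min\{1,Tq_a\}\le p_a$. We may therefore couple the batches with $\Omega$, independently for each coordinate, so that $\Omega_t\subseteq\Omega$ for all $t$. The output $Y$ of Algorithm~\ref{alg:golf} is then supported on $\Omega$. Summing the update rule over all rounds gives
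\[
\lambda Y=\sum_t\big(W^{(t)}+N^{(t)}\big)=X^{(0)}-X^{(T)}+\cP^\perp\sum_tN^{(t)} .
\]
Thus $Y=Z+\cP^\perp S-R$ with $S=\lambda^{-1}\sum_tN^{(t)}$ and $R=\lambda^{-1}X^{(T)}$.

We first bound $R$. Since $\|Z\|_\cG\le1$, identity \eqref{eq:phi} gives
\[
\Phi(\lambda Z)\le3\lambda^2h(\lambda)\|Z\|_F^2\le\tfrac32e^\lambda n^2 .
\]
Lemma~\ref{lem:noise} and \eqref{eq:phi} then yield $\E\|R\|_F^2\le3n^2e^{\lambda-T/20}=3n^2e^{-9\lambda}$. By Markov's inequality, $\|R\|_F\le1/(8n^2)$ except with probability $192n^6e^{-9\lambda}=192\delta_0^3\le\delta_0$.

Next we bound $S$, treating all rounds together. Ordered by $t$ and then by $a$, the matrices $\zeta^{(t)}_aW^{(t)}_aE_a$ form a martingale difference sequence, because $W^{(t)}$ depends only on earlier batches. Clipping guarantees $\|W^{(t)}\|_\cG\le1$ for every outcome. By \eqref{eq:zeta} and (P3), Lemma~\ref{lem:freedman} applies with $L=1/\kappa$ and $v=T/\kappa=\lambda/100$. Except with probability $\delta_0$, we get $\|S\|\le\sqrt{0.06}+3/\kappa<1/4$.

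So the event $\cE$ that $(Y,S,R)$ satisfies \eqref{eq:cert} has probability at least $1-2\delta_0$. To bound the coordinates of the certificate as well, we average over the batches. By Markov's inequality, $\mathbb P[\cE\mid\Omega]\ge1/2$ with probability at least $1-4\delta_0$ over $\Omega$. For such an $\Omega$, replace $(Y,S,R)$ by its conditional expectation $(\bar Y,\bar S,\bar R)$ given $\Omega$ and $\cE$. Then $\bar Y$ is supported on $\Omega$, and \eqref{eq:cert} holds by convexity.

Let $c_a$ be the number of batches containing $a$. For $a\in G$ we always have $|Y_a|\le c_a\sqrt{w_G}/(\lambda q_a)$. Independence across coordinates gives $\E[c_a\mid\Omega]=\one{a\in\Omega}\,Tq_a/p_a$. Conditioning on $\cE$ at most doubles this expectation. Hence $|\bar Y_a|\le2T\sqrt{w_G}/(\lambda p_a)=400\sqrt{w_G}/p_a$.
\end{proof}

Exact recovery now follows by the usual duality argument \cite{Gross11,Recht11}.

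\begin{corollary}\label{cor:recover}
Fix an admissible profile with $\|UV^*\|_\cG\le1$, and let $p_a\ge\min\{1,C_0\rho_a\lambda\}$ for all $a$. Then $M$ is the unique solution of \eqref{eq:nnm} with probability at least $1-\delta$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:inj}, and Theorem~\ref{thm:golf} with $Z=UV^*$. Together they fail with probability at most $5\delta_0\le\delta$. Let $H\ne0$ satisfy $H_\Omega=0$. Then $\|H\|_F\le2n\|\cP^\perp H\|_F$, and in particular $\cP^\perp H\neq0$. Since $\ip YH=0$,
\[
\ip{UV^*}H=-\ip S{\cP^\perp H}+\ip RH\ge-\Big(\frac14+\frac1{4n}\Big)\|\cP^\perp H\|_* .
\]
By \eqref{eq:subgrad}, we conclude that $\|M+H\|_*>\|M\|_*$.
\end{proof}

\section{Matrix Completion}\label{sec:mc}

We now specialize to $\HH=\R^{n_1\times n_2}$ with the basis $E_{ij}=e_ie_j^\top$ and prove the main result. From here on, $C$ denotes a sufficiently large absolute constant, which may differ between statements.

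\begin{theorem}\label{thm:mc}
Let $M\in\R^{n_1\times n_2}$ have rank $r$, and reveal each entry $(i,j)$ independently with probability
\[
p_{ij}\ge\min\Big\{1,\ C\Big(\|u_i\|_2^2+\|v_j\|_2^2+\frac1n\Big)\log\frac n\delta\Big\}.
\]
Then $M$ is the unique solution of \eqref{eq:nnm} with probability at least $1-\delta$.
\end{theorem}

The row leverage scores sum to $r$, and so do the column leverage scores. The smallest permitted probabilities therefore reveal $O(nr\log(n/\delta))$ entries in expectation.

\begin{proof}
Put $\alpha_i=\max\{\|u_i\|_2^2,1/n\}$ and $\beta_j=\max\{\|v_j\|_2^2,1/n\}$. These numbers are at most $1$. We take as groups each entry $(k,l)$ with weight $\alpha_k\beta_l$, each row $k$ with weight $\alpha_k$, and each column $l$ with weight $\beta_l$. The rates are $\rho_{ij}=9(\alpha_i+\beta_j)$. The condition $\|W\|_\cG\le1$ says that, for all $i$ and $j$,
\begin{equation}\label{eq:W}
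W_{ij}^2\le\alpha_i\beta_j,\qquad\sum_lW_{il}^2\le\alpha_i,\qquad\sum_kW_{kj}^2\le\beta_j .
\end{equation}
The matrix $UV^*$ satisfies \eqref{eq:W}. By Corollary~\ref{cor:recover}, it remains to check admissibility.

Let $\Pi=UU^\top$ and $\Gamma=VV^\top$, so that
\begin{equation}\label{eq:PE}
\cP E_{ij}=e_ie_j^\top\Gamma+\Pi e_ie_j^\top(I-\Gamma).
\end{equation}
Each row of the first summand is orthogonal to each row of the second. Hence $\|\cP E_{ij}\|_F^2\le\beta_j+\alpha_i$, which gives (P1). For (P3), we have $|W_{ij}|\le\sqrt{\alpha_i\beta_j}\le\rho_{ij}$. The two sums in (P3) are diagonal matrices with entries $\sum_jW_{ij}^2/\rho_{ij}$ and $\sum_iW_{ij}^2/\rho_{ij}$, and these are at most $1$ by \eqref{eq:W}.

For (P2), fix a row $k$ and a column $l$. Set $x_i=\Pi_{ki}^2/\alpha_k$ and $y_j=\Gamma_{jl}^2/\beta_l$. The Cauchy--Schwarz inequality and the identities $\Pi^2=\Pi$ and $\Gamma^2=\Gamma$ give
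\[
x_i\le\alpha_i,\qquad\sum_ix_i\le1,\qquad y_j\le\beta_j,\qquad\sum_jy_j\le1 .
\]

\noindent\textbf{Case I: $G$ is the entry $(k,l)$.} By \eqref{eq:PE},
\[
(\cP E_{ij})_{kl}=\Pi_{ki}\one{j=l}+\Gamma_{jl}\one{i=k}-\Pi_{ki}\Gamma_{jl}.
\]
Using $W_{ij}^2\le\alpha_i\beta_j$, we find
\[
z_{ij}\le3\big(\alpha_ix_i\one{j=l}+\beta_jy_j\one{i=k}+\alpha_i\beta_jx_iy_j\big).
\]
This is at most $3(\alpha_i+\beta_j)^2\le\rho_{ij}^2$. Moreover, each of $\alpha_i$, $\beta_j$ and $\alpha_i\beta_j$ is at most $\rho_{ij}/9$, so
\[
\sum_{i,j}\frac{z_{ij}}{\rho_{ij}}\le\frac13\Big(\sum_ix_i+\sum_jy_j+\sum_{i,j}x_iy_j\Big)\le1 .
\]

\noindent\textbf{Case II: $G$ is the row $k$.} By \eqref{eq:PE}, row $k$ of $\cP E_{ij}$ has squared norm at most $\beta_j\one{i=k}+\Pi_{ki}^2$. Therefore
\[
z_{ij}\le W_{ij}^2\Big(\frac{\beta_j}{\alpha_k}\one{i=k}+x_i\Big)\le\beta_j^2+\alpha_i^2\beta_j\le\rho_{ij}^2 .
\]
The first of these inequalities and the row bounds in \eqref{eq:W} give
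\[
\sum_{i,j}\frac{z_{ij}}{\rho_{ij}}\le\frac19\Big(\frac1{\alpha_k}\sum_jW_{kj}^2+\sum_i\frac{x_i}{\alpha_i}\sum_jW_{ij}^2\Big)\le\frac29 .
\]
Columns are handled by transposing $M$.
\end{proof}

For a $\mu$-incoherent matrix we have $\mu\geq1$, so $\|u_i\|_2^2+\|v_j\|_2^2+1/n\le3\mu r/\min\{n_1,n_2\}$. This gives the bound for uniform sampling.

\begin{corollary}\label{cor:uniform}
Let $M\in\R^{n_1\times n_2}$ be $\mu$-incoherent of rank $r$. If each entry is revealed independently with probability
\[
p\ge\min\Big\{1,\ \frac{C\mu r\log(n/\delta)}{\min\{n_1,n_2\}}\Big\},
\]
then $M$ is the unique solution of \eqref{eq:nnm} with probability at least $1-\delta$. In particular, an expected number of $O(\mu nr\log(n/\delta))$ entries suffices.
\end{corollary}

\section{Arbitrary Bases and Corrupted Observations}\label{sec:ext}

We return to a general basis, first with exact observations and then with corrupted ones. Up to constant factors, Gross \cite{Gross11} says that $M$ has \emph{coherence} $\nu\ge1$ if one of the following conditions holds.
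\begin{itemize}
\item[(A)] $\|E_a\|^2\le\nu/n$ for all $a$.
\item[(B)] $\|\cP E_a\|_F^2\le\nu r/n$ and $(UV^*)_a^2\le\nu r/n^2$ for all $a$.
\end{itemize}
The normalized Pauli basis satisfies (A) with $\nu=2$. In the entry basis of $\R^{d\times d}$, a $\mu$-incoherent matrix with $(UV^*)_{ij}^2\le\mu r/d^2$ satisfies (B) with $\nu=4\mu$. This is the joint incoherence assumption of \cite{CLMW11,Li13}.

\subsection{Recovery in Any Basis}

\begin{theorem}\label{thm:basis}
Let $M\in\HH$ have rank $r$ and coherence $\nu$. If each coordinate is revealed independently with probability $p\ge\min\{1,C\nu r\log(n/\delta)/n\}$, then $M$ is the unique solution of \eqref{eq:nnm} with probability at least $1-\delta$.
\end{theorem}

For condition (B) the groups are single coordinates, and $\textsc{Clip}(X)_a$ is just the median of $-\theta$, $X_a$ and $\theta$ for a threshold $\theta$.

\begin{lemma}\label{lem:flat}
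Let $\rho\ge1/n$, suppose that $\|\cP E_a\|_F^2\le\rho$ for all $a$, and let all rates equal $\rho$. If every singleton is a group of weight $\theta^2$, then (P2) holds for the singletons. If there are no other groups and $\theta^2=\rho/n$, then the profile is admissible.
\end{lemma}

\begin{proof}
For $G=\{b\}$ we have $z_a\le\ip{\cP E_a}{\cP E_b}^2\le\rho^2$ and $\sum_az_a\le\|\cP E_b\|_F^2\le\rho$. This is (P2). Now let $\theta^2=\rho/n$. Then $|W_a|\|E_a\|\le\sqrt{\rho/n}\le\rho$. The sums $\sum_aE_aE_a^*$ and $\sum_aE_a^*E_a$ do not depend on the choice of orthonormal basis, and they equal $n_2I$ and $n_1I$. So both matrices in (P3) have norm at most $n\theta^2/\rho=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:basis}]
Under (B), combine Corollary~\ref{cor:recover} with Lemma~\ref{lem:flat} for $\rho=\nu r/n$.

Under (A), let all rates equal $\rho=2\nu r/n$. Condition (P1) holds because $\|\cP E_a\|_F^2\le2r\|E_a\|^2\le\rho$. Take as groups the singletons, with weight $r\rho$, and the set of all coordinates, with weight $r$. Then $\|W\|_\cG\le1$ means that $W_a^2\le r\rho$ for all $a$ and $\|W\|_F^2\le r$. This holds for $UV^*$, since $|(UV^*)_a|\le r\|E_a\|$.

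Lemma~\ref{lem:flat} gives (P2) for the singletons. For the large group we have $z_a\le W_a^2\rho/r$, which implies both parts of (P2). Finally, $W_a^2\|E_a\|^2\le W_a^2\rho/r$ implies both parts of (P3). Corollary~\ref{cor:recover} applies again.
\end{proof}

\subsection{Robust Completion and Robust PCA}

Fix an arbitrary matrix $K\in\HH$ before the sample is drawn. Each coordinate is revealed independently with probability $p$, and each revealed coordinate is corrupted independently with probability $\tau$. We observe $y_a=M_a+K_a$ if $a$ is corrupted and $y_a=M_a$ otherwise, without knowing which case occurred.

\begin{theorem}\label{thm:robust}
Let $M$ have rank $r$ and satisfy (B), and let $0<\tau<1/2$. If
\[
1\ge p\ge\frac{C\nu r\log(n/\delta)}{(1-2\tau)^2\,n},
\]
then with probability at least $1-\delta$ the matrix $M$ is the unique minimizer of
\[
F(X):=\|X\|_*+\gamma\sum_{a\in\Omega}|X_a-y_a|,\qquad\text{where}\quad\gamma=\frac1{125\sqrt{pn\lambda}} .
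\]
\end{theorem}

For $p=1$ and constant $\tau$, this is robust PCA up to rank of order $n/(\nu\log n)$, compared with $n/(\nu\log^2n)$ in \cite{CLMW11}. The reduction to random signs and the averaging of two certificates below follow \cite{CLMW11,Li13}. The new input is Theorem~\ref{thm:golf}, including its bound on $|Y_a|$.

\begin{proof}
Define
\[
p_0=(1-2\tau)p,\qquad\eta=10^{-5}(1-2\tau),\qquad\rho=\eta^2p/\lambda,\qquad\theta=\sqrt{\rho/n}.
\]
For large $C$ we have $4\nu r/n\le\rho\le1$. It follows that $pn\ge\lambda$, that $p_0\ge C_0\rho\lambda$, and that $\gamma=800\theta/p_0\ge1/n$. Condition (B) gives $\|\cP E_a\|_F^2\le\rho$ and $|(UV^*)_a|\le\theta/2$. We use the admissible profile of Lemma~\ref{lem:flat}.

We generate the observations as follows. Let $\Omega_0$ contain each coordinate independently with probability $p_0$. Independently, let $B\in\HH$ have independent symmetric coordinates in $\{-1,0,1\}$, each nonzero with probability $2\tau p/(1-p_0)\le p$. Reveal $a$ if $a\in\Omega_0$ or $B_a\ne0$. Corrupt $a$ if $a\notin\Omega_0$ and $B_a=\sgn K_a$, where $\sgn0:=1$. Each coordinate is then revealed with probability $p$ and corrupted with probability $\tau p$, as required.

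Call the pair $(\Omega_0,B)$ \emph{good} if there are $Y,S,R\in\HH$, with $Y$ supported on $\Omega_0$, such that
\begin{equation}\label{eq:good}
Y+\gamma B=UV^*+\cP^\perp S-R,\qquad\max_a|Y_a|\le\frac\gamma2,\qquad\|S\|\le\frac12,\qquad\|R\|_F\le\frac1{8n^2}.
\end{equation}
Apply Lemma~\ref{lem:freedman} to $B=\sum_aB_aE_a$ with $L=1$ and $v=pn$. Apply it also to each scalar $(\cP B)_b=\sum_aB_a\ip{E_a}{\cP E_b}$ with $L=\rho$ and $v=p\rho$. Except with probability $2\delta_0$, we get
\[
\gamma\|B\|\le6\gamma\sqrt{pn\lambda}\le\frac14,\qquad\gamma\max_b|(\cP B)_b|\le6\gamma\eta p\le\frac\theta2 .
\]
Condition on such a $B$, and put $Z=UV^*-\gamma\cP B$. Then $\|Z\|_\cG\le1$ and $\|Z\|_F\le\theta\sqrt m\le n$. Theorem~\ref{thm:golf}, applied to $\Omega_0$, gives a certificate for $Z$ with $|Y_a|\le400\theta/p_0=\gamma/2$. Replacing $S$ by $S+\gamma B$ yields \eqref{eq:good}. So $(\Omega_0,B)$ is good except with probability $6\delta_0$.

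Let $B'$ be obtained from $B$ by flipping the signs on $\Omega_0$. The pair $(\Omega_0,B')$ has the same distribution as $(\Omega_0,B)$. Except with probability $13\delta_0\le\delta$, both pairs are good and the conclusion of Lemma~\ref{lem:inj} holds for $\Omega_0$. Averaging the two certificates gives \eqref{eq:good} with $B$ replaced by $\bar B=(B+B')/2$. This matrix vanishes on $\Omega_0$ and equals $B$ elsewhere.

Now let $H\ne0$. For a corrupted $a$ we have $|H_a-K_a|-|K_a|\ge-\bar B_aH_a$. For every other $a\in\Omega\setminus\Omega_0$ we have $|H_a|\ge-\bar B_aH_a$. By \eqref{eq:subgrad} and \eqref{eq:good},
\begin{align*}
F(M+H)-F(M)&\ge\ip{UV^*-\gamma\bar B}H+\|\cP^\perp H\|_*+\gamma\|H_{\Omega_0}\|_1\\
&\ge\frac12\|\cP^\perp H\|_*+\frac\gamma2\|H_{\Omega_0}\|_1-\frac{\|H\|_F}{8n^2}.
\end{align*}
Since $\gamma\ge1/n$, Lemma~\ref{lem:inj} shows that the first two terms add up to at least $\|H\|_F/(4n^2)$. Hence $F(M+H)>F(M)$.
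\end{proof}

\section{Lower Bounds}\label{sec:lb}

The remaining logarithm cannot be removed. The reason is the coupon collector argument of Cand\`es and Tao \cite{CT10}. We include a version of it whose instances also satisfy (B). It shows that Corollary~\ref{cor:uniform}, Theorem~\ref{thm:basis} under (B), and Theorem~\ref{thm:robust} for constant $\tau$ are all tight in the worst case, up to constant factors.

\begin{theorem}\label{thm:lb}
Let $d,r,\ell$ be positive integers with $r\ell\le d$, and put $\mu=d/(r\ell)$. There is a finite family of $3\mu$-incoherent $d\times d$ matrices of rank $r$, each with $(UV^*)_{ij}^2\le3\mu r/d^2$ for all $i,j$, that has the following property. Suppose that entries are revealed independently with probability $p$, and that some algorithm recovers each member with probability at least $1-\delta$. Then
\[
p\ge\min\Big\{\frac12,\ \frac{\mu r}{2d}\log\frac d{4\delta}\Big\}.
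\]
\end{theorem}

The instances hide $dr$ independent signs, each of which affects only $\ell$ entries.

\begin{proof}
Let the columns of $V_0\in\R^{d\times r}$ be the normalized indicator vectors of disjoint sets $J_1,\dots,J_r$ of size $\ell$. Let $U_0$ consist of $r$ columns of the orthonormal discrete cosine matrix, whose entries have absolute value at most $\sqrt{2/d}$. For $\Xi\in\{-1,1\}^{d\times r}$, put $A=U_0+\varepsilon\Xi$ and $M_\Xi=AV_0^\top$.

Fix $\varepsilon>0$ so small that, for every $\Xi$, the matrix $A$ has rank $r$ and all entries of $\tilde U=A(A^\top A)^{-1/2}$ have absolute value at most $\sqrt{3/d}$. The row leverage scores of $M_\Xi$ are then at most $3r/d$, and its column leverage scores are at most $1/\ell=\mu r/d$. The squared entries of $UV^*=\tilde UV_0^\top$ are at most $3/(d\ell)=3\mu r/d^2$.

Choose $\Xi$ uniformly at random. The sign $\Xi_{ik}$ affects only the entries in $\{i\}\times J_k$, and these sets are disjoint. With probability $(1-p)^\ell$ none of these entries is revealed, and the algorithm must guess the sign. Its average success probability is therefore at most
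\[
\Big(1-\tfrac12(1-p)^\ell\Big)^{dr}\le\exp\Big(-\tfrac d2(1-p)^\ell\Big).
\]
This must be at least $1-\delta\ge e^{-2\delta}$, so $(1-p)^\ell\le4\delta/d$. For $p\le1/2$ we have $1-p\ge e^{-2p}$, and the bound on $p$ follows.
\end{proof}

\end{document}
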